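\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}\newcommand{\e}{\mathbf e}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rk}{rk}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemdef}[theorem]{Lemma-Definition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

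\title{Kulikov models of complex tori in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semistable one-parameter degenerations of compact complex tori whose total space has trivial canonical bundle. The dimension is arbitrary, and no K\"ahler or algebraicity assumption is made. These degenerations correspond to periodic unimodular triangulations of piecewise linear graphs in the space of invariant $1$-cycles. Linear graphs give Mumford's degenerations, and all other graphs give central fibres with a component outside Fujiki's class.

We also decide when a semistable degeneration of tori becomes bimeromorphic to such a model after base change. In particular, the theorem of Kulikov and Persson--Pinkham holds for tori of every dimension, and for maximal degenerations it needs no hypothesis on the central fibre.
\end{abstract}

\maketitle
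\tableofcontents

\section{Introduction}

The goal of this paper is to answer the following

\smallskip
\textbf{Question:} What are the semistable degenerations of complex tori with trivial canonical bundle, and which semistable degenerations of tori can be brought into this form?
\smallskip

We first fix the terminology. Let $\Delta$ be a disc with coordinate $t$, which we shrink whenever convenient, and let $\Delta^*=\Delta\setminus\{0\}$. A \textbf{semistable degeneration} of tori is a proper holomorphic map $\pi:X\to\Delta$ from a complex manifold, smooth over $\Delta^*$ with fibres compact complex tori of dimension $n$, and given near each point of $X_0$ by $t=x_0\cdots x_k$ in suitable coordinates $x_0,\dots,x_n$. It is a \textbf{Kulikov degeneration} if $K_X$ is trivial. By a \emph{component} of $X_0$ we mean the normalization of an irreducible component. Its \emph{double locus} is the preimage of the singular locus of $X_0$.

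For $n=1$ the Question is answered by Kodaira's classification of singular fibres. For $n=2$ it was answered by Kulikov \cite{Kul}, Persson \cite{Per} and Persson--Pinkham \cite{PP}, provided that the components of $X_0$ are algebraic or K\"ahler. Without this proviso, degenerations of surfaces can have other components, such as Hopf surfaces \cite{Per,Nis}. Schr\"oer and Siebert \cite{SS} point out the lack of general results on non-K\"ahler degenerations, and treat irreducible degenerations of Kodaira surfaces as a case simpler than those of tori and K3 surfaces.

In higher dimension, Mumford's construction \cite{Mum} provides Kulikov degenerations of polarized abelian varieties, see \cite{Kun,HN}. The same construction applies to maximal degenerations of non-algebraic tori, as in the recent work of Yang \cite{Yan}. Catanese \cite{Cat} proved that a smooth central fibre is a torus. To our knowledge, no classification of all Kulikov degenerations of tori was available for $n\ge3$.

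The classification below contains more than Mumford's examples, even when the smooth fibres are abelian varieties. For instance, a product of three elliptic curves has a Kulikov degeneration with a component diffeomorphic to $S^3\times S^3$.

\subsection*{The results}
Let $X$ be a semistable degeneration. Choose a section through a smooth point of $X_0$, and use it as the zero section of the family $A:=X\setminus X_0\to\Delta^*$. A \textbf{model} of $A$ is a semistable degeneration, identified with $A$ over $\Delta^*$, to which the zero section extends. Maps between models are required to be the identity on $A$.

The monodromy on $\Gamma=H_1(X_t,\Z)$ has the form $1+N$ with $N^2=0$. We set
$$M=\ker N,\qquad \Lambda=N\Gamma,\qquad W=\Lambda_\R\subseteq M_\R,\qquad r=\rk N.$$
The limit of the periods determines a linear projection $p:M_\R\to W$, which is usually irrational (see \S\ref{Sub:periods} and Proposition \ref{P:nondeg}). A \textbf{Kulikov complex} is a $\Lambda$-periodic simplicial complex $\Sigma$ of unimodular lattice simplices in $M_\R$ such that
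$$p:|\Sigma|\longrightarrow W\quad\text{is bijective.}$$
It is \emph{flat} if $|\Sigma|=W$. In Section \ref{S:construction} we attach to $\Sigma$ a Kulikov degeneration $X_\Sigma$. It is the quotient by $\C^{n-r}\times\Z^r$ of an open subset of a toric variety of dimension $2n-r+1$. For flat $\Sigma$, it is the analytic version of Mumford's construction.

Our first result says that there are no other Kulikov degenerations.

\begin{theoremalpha}[see \S\ref{Sub:class}]\label{ThmA}
The map $\Sigma\mapsto X_\Sigma$ is a bijection
$$\left\{\begin{gathered}\text{Kulikov complexes}\\ \text{having $0$ as a vertex}\end{gathered}\right\}\longrightarrow
\left\{\begin{gathered}\text{Kulikov models of $A$}\\ \text{up to isomorphism}\end{gathered}\right\}.$$
Every Kulikov degeneration of tori has trivial relative logarithmic tangent bundle, and its dual complex is homeomorphic to a real torus of dimension $r$. Its components are quotients of smooth toric varieties by free and proper actions of $\C^{n-r}$.
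\end{theoremalpha}

Since limit mixed Hodge structures are not available, the proof starts from scratch. We attach a vector of $M$ to each component of the central fibre of a covering of $X$. These vectors span a periodic polyhedral set $S(X)\subseteq M_\R$, the \textbf{tropical support} of $X$, which is defined for every semistable degeneration (Lemma-Definition \ref{LD:support}). The maximum principle, applied on an extremal component, shows that the limit of the periods is nondegenerate. If $K_X$ is trivial, it follows that the translations of the smooth fibres extend to $X$ and act transitively on each stratum of $X_0$. Then $p:S(X)\to W$ is injective because $X$ is separated, and surjective because $\pi$ is proper. This way of turning separatedness and properness into a condition on the set of orbits is the one used for compactified Jacobians by Pagani--Tommasi \cite{PT} and Fava--Pagani--Viviani \cite{FPV}.

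The second result deals with the existence of Kulikov models in a given bimeromorphic class. Recall that a compact complex manifold is in \emph{Fujiki's class} if it is bimeromorphic to a K\"ahler manifold.

\begin{theoremalpha}[see \S\ref{Sub:exist}]\label{ThmB}
Let $X$ be a semistable degeneration of tori of dimension $n$.
\begin{enumerate}
\item There is a finite base change after which $X$ is bimeromorphic, over the disc, to a Kulikov degeneration if and only if $p$ is injective on $S(X)$.
\item If all components of $X_0$ are in Fujiki's class, or if $r=n$, then $X$ is bimeromorphic to $X_\Sigma$ for every flat Kulikov complex $\Sigma$. No base change is needed.
\end{enumerate}
\end{theoremalpha}

Part (2) is the Kulikov--Persson--Pinkham theorem for tori of any dimension. The condition in Part (1) can fail for every $n\geq2$, see \S\ref{Sub:nonexist}.

Finally, we locate Mumford's models among all Kulikov models.

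\begin{theoremalpha}[see \S\ref{Sub:flat}]\label{ThmC}
Let $\Sigma$ and $\Sigma'$ be Kulikov complexes having $0$ as a vertex.
\begin{enumerate}
\item All components of the central fibre of $X_\Sigma$ are in Fujiki's class if and only if $\Sigma$ is flat.
\item The models $X_\Sigma$ and $X_{\Sigma'}$ are bimeromorphic if and only if $|\Sigma|=|\Sigma'|$.
\item If $r=0$ or $r=n$, then $\Sigma$ is flat. If $0<r<n$, then after any base change of degree at least $2$ the family $A$ has infinitely many pairwise non-bimeromorphic Kulikov models.
\end{enumerate}
\end{theoremalpha}

\subsection*{Open questions}
Two natural problems are not addressed here.
\begin{enumerate}
\item Is there an analogue of Theorem \ref{ThmA} for semistable families over a polydisc?
\item The components in Theorem \ref{ThmA} are complex manifolds with a maximal torus action in the sense of Ishida \cite{Ish}. Does every such compact manifold occur as a component?
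\end{enumerate}

\subsection*{Outline of the paper}
Section \ref{S:comb} contains the linear algebra of periods and the combinatorics of Kulikov complexes. Section \ref{S:construction} constructs $X_\Sigma$. Section \ref{S:semistable} studies the periods and the tropical support of an arbitrary semistable degeneration. The three theorems are proved in Section \ref{S:Kulikov}, and Section \ref{S:examples} gives examples.

\section{Kulikov complexes}\label{S:comb}

We write $\rho=-\log|t|$. After shrinking $\Delta$, we may assume that $\rho$ is as large as we like and that any given holomorphic function on $\Delta$ is bounded. Constants implicit in $O(\cdot)$ do not depend on $t$.

\subsection{Period data}\label{Sub:periods}

\begin{definition}\label{D:period}
Let $V$ be a complex vector space of dimension $n$. A \emph{period datum} consists of a lattice $\Gamma$ of rank $2n$, an endomorphism $N$ of $\Gamma$ with $N^2=0$, and homomorphisms $P_t:\Gamma\to V$ depending holomorphically on $t\in\Delta$. With $M,\Lambda,W,r$ as in the Introduction, we require that
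\begin{equation}\label{E:nondeg}
M_\R\oplus W\longrightarrow V,\qquad (m,w)\mapsto P_t(m)+iP_t(w)
\end{equation}
is an isomorphism for $t=0$, and hence for all small $t$.
\end{definition}

For $y\in M_\R$, let $p_t(y)$ be the unique element of $W$ such that
$$iP_t(y)\equiv iP_t(p_t(y))\pmod{P_t(M_\R)}.$$
Then $p_t$ is a projection of $M_\R$ onto $W$. We put $p=p_0$, so that $p_t=p+O(|t|)$. By \eqref{E:nondeg}, the $\C$-linear map $P_t:M_\C\to V$ is surjective, so its kernel $\h_t$ has dimension $n-r$. For $x,y\in M_\R$ we have $x+iy\in\h_t$ exactly when $iP_t(y)=-P_t(x)$. Therefore
\begin{equation}\label{E:Im}
\Im:\h_t\longrightarrow\ker p_t\quad\text{is an $\R$-linear isomorphism.}
\end{equation}

For $t\neq0$, the \emph{periods} of the datum are
\begin{equation}\label{E:periods}
\Pi_t(\gamma)=P_t(\gamma)+\frac{\log t}{2\pi i}P_t(N\gamma),\qquad\gamma\in\Gamma.
\end{equation}
Define $\ell=\ell_t:V\to W$ by $z\equiv\frac{i}{2\pi}P_t(\ell(z))$ modulo $P_t(M_\R)$. Then
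\begin{equation}\label{E:ell}
\ell(\Pi_t(\gamma))=\rho N\gamma+O(|\gamma|).
\end{equation}
Hence $\Pi_t(\Gamma)$ is a lattice in $V$, independent of the branch of $\log t$, and its covolume is comparable to $\rho^r$. We obtain families $\wt A\to A\to\Delta^*$ with fibres
$$\wt A_t=V/P_t(M),\qquad A_t=V/\Pi_t(\Gamma).$$
The map $\ell$ descends to $\wt A$.

\begin{remark}\label{R:unique}
\begin{enumerate}
\item Suppose that two period data define the same family $A$ with its zero section. They have the same $\Gamma$ and $N$, and $P'_t=g(t)P_t$ for a holomorphic map $g:\Delta^*\to GL(V)$. Since $P_0$ and $P_0'$ are surjective on $M_\C$, both $g$ and $g^{-1}$ extend holomorphically to $\Delta$. In particular, $\h_t$ and $p_t$ depend only on $A$.
\item The pull-back $A^{(m)}$ of $A$ under $t\mapsto t^m$ has period datum $(\Gamma,mN,P_{t^m})$. Thus $M$, $W$ and $p$ are unchanged, while $\Lambda$ is replaced by $m\Lambda$.
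\end{enumerate}
\end{remark}

\subsection{Sheets and their triangulations}

A simplex with vertices $b_0,\dots,b_k\in M$ is \emph{unimodular} if the vectors $b_j-b_0$, for $1\le j\le k$, are part of a basis of $M$.

\begin{definition}
A \emph{sheet} is a subset $S\subseteq M_\R$ which is the union of the $\Lambda$-translates of finitely many rational polytopes, and on which $p:S\to W$ is bijective. A \emph{Kulikov complex} is a $\Lambda$-invariant simplicial complex of unimodular simplices in $M_\R$, finite modulo $\Lambda$, whose support is a sheet.
\end{definition}

Every point of $M$ in the support of a Kulikov complex is a vertex.

\begin{lemma}\label{L:Lip}
Let $S$ be a sheet. For all small $t$ the map $p_t:S\to W$ is bijective, and its inverse is Lipschitz with a constant independent of $t$.
\end{lemma}
\begin{proof}
The map $S/\Lambda\to W/\Lambda$ is a continuous bijection of compact Hausdorff spaces. So $S=\{w+\varphi(w):w\in W\}$ for a continuous periodic function $\varphi:W\to\ker p$. This function is piecewise affine with finitely many pieces modulo $\Lambda$, hence Lipschitz. Now
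$$p_t(w+\varphi(w))=w+(p_t-p)\varphi(w),$$
and the last term has Lipschitz constant at most $1/2$ for small $t$. The contraction principle gives both claims.
\end{proof}

\begin{fact}[{\cite[Ch.~III, Thm.~4.1]{KKMS}}]\label{F:KKMS}
A finite polyhedral complex of lattice polytopes, with compatible integral structures, admits a subdivision into unimodular simplices after dilation by a suitable positive integer.
\end{fact}

\begin{lemma}\label{L:exist}
Put $L=W\cap M$.
\begin{enumerate}
\item Flat Kulikov complexes exist.
\item For every sheet $S$ there is $m\geq1$ such that $mS$ is the support of a Kulikov complex for $A^{(m)}$.
\item If $r<n$ and $\Lambda\neq L$, then infinitely many sheets containing $0$ are supports of Kulikov complexes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\eta_1,\dots,\eta_r$ be the coordinates of $W$ with respect to a basis of $L$. The hyperplanes $\eta_i\in\Z$ and $\eta_i-\eta_j\in\Z$ cut out an $L$-invariant triangulation $\Sigma_0$ which is unimodular for $L$. It is also unimodular for $M$, since $L$ is saturated.

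(2) Take a $\Lambda$-invariant rational triangulation of $S$, so fine that its quotient by $\Lambda$ is a simplicial complex. Clear denominators and apply Fact \ref{F:KKMS} to the quotient.

(3) By the elementary divisor theorem, we can choose the basis in (1) so that $\eta_1(\Lambda)=q\Z$ with $q\geq2$. Let $F:\R\to\R$ be linear between consecutive integers, with value $1$ on $1+q\Z$ and value $0$ on all other integers. Let $u\in M$ have primitive class in $M/L$. After adding an element of $L$, we may assume that $|\eta_1(p(u))|<1$. The map
$$\psi:W\to M_\R,\qquad\psi(w)=w+F(\eta_1(w))\,u$$
fixes $0$, commutes with $\Lambda$, and is affine on the simplices of $\Sigma_0$. There is a retraction $M\to L$ which kills $u$. It is a left inverse of $\psi$, so $\psi(\Sigma_0)$ is a unimodular simplicial complex.

The map $p\circ\psi$ is a translation on each level set of $\eta_1$. It acts on the levels by $x\mapsto x+F(x)\eta_1(p(u))$, which is an increasing bijection of $\R$. So $\psi(\Sigma_0)$ is a Kulikov complex. Its support spans $W+\R u$. There are infinitely many such subspaces, because $M/L$ has rank $2(n-r)\geq2$.
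\end{proof}

\section{The degeneration attached to a Kulikov complex}\label{S:construction}

We fix a period datum. The construction in this section combines Mumford's quotient by a lattice \cite{Mum} with the quotients by complex vector groups that produce the manifolds of Meersseman, Bosio and Ishida \cite{Mee,Bos,Ish}.

\subsection{The smooth fibres}
Let $T=M\otimes\C^*$, and write $\lambda^b=b\otimes\lambda$. Let $\e:M_\C\to T$ be given by $\e(cb)=\exp(2\pi ic)^b$. Let $\Log:T\to M_\R$ be the homomorphism with $\Log(\lambda^b)=-\log|\lambda|\,b$, so that $\Log\e(\zeta)=2\pi\Im\zeta$.

Choose a complement $\Gamma'$ of $M$ in $\Gamma$. Choose also, holomorphically in $t\in\Delta$, isomorphisms $h_t:\C^{n-r}\to\h_t$ and right inverses $s_t:V\to M_\C$ of $P_t$. The group $G=\C^{n-r}\times\Gamma'$ acts on $T\times\Delta^*$, through multiplication by
$$g_t(w,\gamma)=\e\big(h_t(w)+s_tP_t(\gamma)\big)\,t^{N\gamma}.$$
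By \eqref{E:periods}, the map $\e(\zeta)\mapsto P_t(\zeta)$ gives identifications
$$(T\times\Delta^*)/\C^{n-r}=\wt A,\qquad (T\times\Delta^*)/G=A,$$
under which $\ell$ becomes $p_t\circ\Log$. We have
\begin{equation}\label{E:shift}
\Log g_t(w,\gamma)=2\pi\Im h_t(w)+\rho N\gamma+O(|\gamma|).
\end{equation}
By \eqref{E:Im} and \eqref{E:shift}, the action is free and proper, so both quotient maps are principal bundles.

\subsection{The central fibre}
Let $\Sigma$ be a Kulikov complex. The cones over $\sigma\times\{1\}$, for $\sigma\in\Sigma$, form a fan in $M_\R\oplus\R$. Its toric variety is smooth, separated and locally of finite type, and it maps to the $t$-line. Let $Y_\Sigma\supset T\times\Delta^*$ be the part lying over $\Delta$.

Let $\sigma$ have vertices $b_0,\dots,b_k$, and let $M_2\subseteq M$ be a complement of the span of the $b_j-b_0$. The chart of $\sigma$ has coordinates $(y_0,\dots,y_k,\lambda)\in\C^{k+1}\times(M_2\otimes\C^*)$. Where $t\neq0$, it is identified with $T\times\Delta^*$ by
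\begin{equation}\label{E:chart}
(y_0,\dots,y_k,\lambda)\longmapsto\big(y_0^{b_0}\cdots y_k^{b_k}\lambda,\ y_0\cdots y_k\big).
\end{equation}
The central fibre of $Y_\Sigma$ has one component $Y_b$ for each vertex $b$. It is the toric variety whose fan consists of the cones spanned by $\sigma-b$, for $\sigma\ni b$. Since $\Sigma$ is $\Lambda$-invariant, the action of $G$ extends holomorphically to $Y_\Sigma$, and $(w,\gamma)$ sends $Y_b$ to $Y_{b+N\gamma}$.

\begin{lemma}\label{L:proper}
After shrinking $\Delta$, the group $G$ acts freely and properly on $Y_\Sigma$, and the quotient is proper over $\Delta$.
\end{lemma}
\begin{proof}
Set $B(\sigma,C)=\{(y,t)\in T\times\Delta^*:\dist(\Log y,\rho\sigma)\leq C\}$. In the chart \eqref{E:chart} we have $\Log y=\sum\xi_jb_j+\Log\lambda$, where $\xi_j=-\log|y_j|$ and $\sum\xi_j=\rho$. So a bound on $\dist(\Log y,\rho\sigma)$ is equivalent to a lower bound on the $\xi_j$ together with a bound on $\Log\lambda$. This has two consequences:
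\begin{enumerate}[(a)]
\item each point of $Y_\Sigma$ has an open neighbourhood whose intersection with $T\times\Delta^*$ lies in some $B(\sigma,C)$;
\item the part of $B(\sigma,C)$ over a closed subdisc of $\Delta$ is relatively compact in $Y_\Sigma$.
\end{enumerate}

Let $U,U'$ be open sets as in (a), and suppose that $(w,\gamma)U$ meets $U'$. The intersection is open, so it contains a point with $t\neq0$. By \eqref{E:shift}, there are $a\in\sigma$ and $a'\in\sigma'$ with
$$2\pi\Im h_t(w)+\rho N\gamma+O(|\gamma|)=\rho(a'-a)+O(1).$$
Applying $p_t$ kills the first term. As $\rho$ is large and $N$ is injective on $\Gamma'$, we find that $\gamma$ is bounded. The point $a''=a+N\gamma$ lies in $|\Sigma|$, and
$$2\pi\Im h_t(w)=\rho(a'-a'')+O(1).$$
Applying $p_t$ again gives $\rho\,p_t(a'-a'')=O(1)$. Lemma \ref{L:Lip} then yields $\rho(a'-a'')=O(1)$, so $w$ is bounded by \eqref{E:Im}. Hence the action is proper. It is free because $G$ has no nontrivial compact subgroup.

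Now let $(y,t)\in T\times\Delta^*$. By \eqref{E:shift}, after acting by $\Gamma'$ we may assume that $p_t(\Log y)/\rho$ lies in a fixed bounded subset of $W$. By Lemma \ref{L:Lip} it equals $p_t(a)$, where $a$ belongs to one of finitely many simplices $\sigma_1,\dots,\sigma_l$ that do not depend on $(y,t)$. By \eqref{E:Im}, after acting by $\C^{n-r}$ we have $\Log y=\rho a$. So the sets $B(\sigma_i,0)$ together surject onto $A$. Since $A$ is dense in the Hausdorff space $Y_\Sigma/G$, properness over $\Delta$ follows from (b).
\end{proof}

\begin{proposition}\label{P:XSigma}
The manifold $X_\Sigma:=Y_\Sigma/G$ is a Kulikov degeneration which restricts to $A$ over $\Delta^*$. Its components are the quotients $Y_b/\C^{n-r}$, for $b$ a vertex modulo $\Lambda$. Its dual complex is $\Sigma/\Lambda$, which is homeomorphic to $W/\Lambda$. If $0$ is a vertex of $\Sigma$, then $X_\Sigma$ is a model of $A$.
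\end{proposition}
\begin{proof}
The quotient map is a submersion, and the divisors $Y_b$ are invariant under $\C^{n-r}$. Locally, they are therefore the preimages of smooth transversal hypersurfaces along which $t$ vanishes to order one. So $X_\Sigma$ is semistable. The group $\Gamma'$ permutes the simplices of $\Sigma$ freely, which gives the components and the dual complex.

Let $\theta$ be a nonzero invariant form of top degree on $T$. By \eqref{E:chart}, the form $\theta\wedge dt$ extends to a nowhere vanishing form on $Y_\Sigma$, and it is $G$-invariant. Its contraction with the $n-r$ vector fields generating the action of $\C^{n-r}$ descends to a trivialization of $K_{X_\Sigma}$. Finally, the section $t\mapsto(1,t)$ extends to the chart of the vertex $0$.
\end{proof}

\section{Semistable degenerations}\label{S:semistable}

In this section $\pi:X\to\Delta$ is any semistable degeneration, $o$ is a section, and $A=X\setminus X_0$. The central fibre is connected, because the other fibres are. For $U\subseteq X$ we write $U^*=U\setminus X_0$.

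\subsection{Periods}
Let $\Omega$ be the sheaf of relative logarithmic $1$-forms. In local coordinates it has the basis $d\log x_1,\dots,d\log x_k,dx_{k+1},\dots,dx_n$. The dual basis consists of the fields
$$\delta_j=x_j\partial_{x_j}-x_0\partial_{x_0}\quad(1\leq j\leq k),\qquad \partial_{x_{k+1}},\dots,\partial_{x_n}.$$
By Grauert's theorem $\pi_*\Omega$ is coherent. It is torsion free, hence free of rank $n$. Choose a basis $\alpha_1,\dots,\alpha_n$, and view it as a form $\alpha$ with values in $V=\C^n$. It is closed, because it is closed on the smooth fibres. No nonzero $\C$-linear combination of the elements of a basis is divisible by $t$. Since $X_0$ is reduced, this means that
\begin{equation}\label{E:basis}
\text{if $a\in V^*$ and $a(\alpha)$ vanishes on the smooth locus of $X_0$, then $a=0$.}
\end{equation}

The integral $z=\int_o\alpha$ identifies $A_t$ with the quotient of $V$ by its lattice of periods $\Gamma$. We regard periods as multivalued holomorphic functions on $\Delta^*$. For the moment, let $M\subseteq\Gamma$ be the group of periods that are single valued and extend holomorphically to $\Delta$. A multivalued function near a point of $X_0$ is \emph{logarithmic} if it has the form
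$$\sum_{j=0}^k\frac{\log x_j}{2\pi i}\,\beta_j(t)+f,\qquad \beta_j\in M,\quad f\text{ holomorphic}.$$
Such a function is well defined modulo $M$. The property does not depend on the coordinates, and it passes to nearby points of $X_0$.

\begin{lemma}\label{L:log}
Near every point of $X_0$, the function $z$ is congruent modulo periods to a logarithmic function.
\end{lemma}
\begin{proof}
We first find a logarithmic primitive of $\alpha$ on a small polydisc $U$. This is the relative logarithmic Poincar\'e lemma, compare \cite{Ste}. After integrating in $x_{k+1},\dots,x_n$, we are left with a form $\sum_{j=1}^kg_j(x_0,\dots,x_k)\,d\log x_j$ satisfying $\delta_ig_j=\delta_jg_i$. Write $g_j=\sum_I g_{j,I}x^I$, and note that $\delta_jx^I=(I_j-I_0)x^I$. If $x^I$ is not a power of $t$, then the number $f_I=g_{j,I}/(I_j-I_0)$ is the same for all $j$ with $I_j\neq I_0$. The series $\sum f_Ix^I$ converges, since the denominators are nonzero integers. We obtain
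$$\alpha=\sum_{j=1}^k\frac{d\log x_j}{2\pi i}\,\beta_j(t)+df$$
with $\beta_j$ and $f$ holomorphic. Here $\beta_j(t)$ is the period of the loop in $X_t$ along which $x_j$ and $x_0$ rotate in opposite directions. So $\beta_j\in M$, and $\alpha=dF$ with $F$ logarithmic. The fibres of $U^*\to\Delta^*$ are connected, hence $z=F+c(t)$ for a section $c$ of $A$.

Suppose that the statement holds at some point of $U\cap X_0$. Then it holds at a smooth point of $U\cap X_0$. Restricting $z-F$ to a section through that point, we see that $c$ is the sum of a holomorphic function and of $\frac{\log t}{2\pi i}\beta(t)$ with $\beta\in M$. Since $\log t=\sum\log x_j$, the statement holds on all of $U\cap X_0$. So the set where it holds is open and closed in $X_0$. It contains $o(0)$, because there $c=-F\circ o$.
\end{proof}

\begin{lemma}\label{L:periods}
The periods have the form \eqref{E:periods}, with $P_t$ holomorphic on $\Delta$, with $N^2=0$, and with $\ker N=M$.
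\end{lemma}
\begin{proof}
Let $\Gamma_1\subseteq\Gamma$ be the group of periods that are the sum of a holomorphic function on $\Delta$ and of $\frac{\log t}{2\pi i}\beta(t)$ with $\beta\in M$. It contains $M$ and is stable under monodromy. Consider the covering $A_1\to A$ with fibres $V/\Gamma_1\to V/\Gamma$.

By Lemma \ref{L:log}, each point of $X_0$ has a neighbourhood $U$ such that a logarithmic function defines a section of this covering over $U^*$. At a smooth point of $X_0$, two logarithmic representatives of $z$ differ by an element of $\Gamma_1$. So two such sections agree near the smooth points of $X_0$ where both are defined. They then agree near the singular points as well, since $U^*$ is connected for a polydisc $U$. Hence they glue on the complement of $X_0$ in a neighbourhood of $X_0$. As $\pi$ is proper, the connected covering $V/\Gamma_1\to V/\Gamma$ has a section for small $t$, and $\Gamma_1=\Gamma$.

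Let $P_t(\gamma)$ be the holomorphic part of a period $\gamma$, and let $N\gamma\in M$ be its coefficient $\beta$. Then $\ker N=M$, and so $N^2=0$.
\end{proof}

\subsection{The tropical support}
The covering $\wt A\to A$, with fibres $V/P_t(M)$ over $\Delta^*$, has group $\Gamma/M$. By Lemma \ref{L:log}, it is trivial over $U^*$ for small neighbourhoods $U$ of points of $X_0$. It therefore extends to an unramified covering $\wt X\to X$.

\begin{lemdef}\label{LD:support}
There is a unique way to attach a vector $b(D)\in M$ to each component $D$ of $\wt X_0$ such that, near each $x\in\wt X_0$,
\begin{equation}\label{E:normal}
z\equiv\sum_{j=0}^k\frac{\log x_j}{2\pi i}\,P_t(b_j)+f\pmod{P_t(M)}.
\end{equation}
Here $f$ is holomorphic, and $b_j$ is the vector of the component containing the branch $\{x_j=0\}$. We have $b(\gamma D)=b(D)+N\gamma$, and each component of $\wt X_0$ maps isomorphically onto a component of $X_0$.

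Put $\sigma_x=\conv(b_0,\dots,b_k)$. The \emph{tropical support} of $X$ is
$$S(X)=\bigcup_{x\in\wt X_0}\sigma_x\subseteq M_\R.$$
It contains $0$, and there are finitely many polytopes $\sigma_x$ modulo $\Lambda$.
\end{lemdef}
\begin{proof}
Lemmas \ref{L:log} and \ref{L:periods} give an expression \eqref{E:normal} near every point. At a smooth point of $\wt X_0$ on the branch $\{x_j=0\}$, it says that $z-\frac{\log t}{2\pi i}P_t(b_j)$ is holomorphic modulo $P_t(M)$. This determines $b_j$, and shows that it is constant along each component. The formula for $b(\gamma D)$ follows from \eqref{E:periods}. It implies that $\Gamma/M$ permutes the components freely, so each of them maps with degree one to its image. The component met by the zero section has vector $0$. The finiteness follows from the compactness of $X_0$.
\end{proof}

\begin{proposition}\label{P:nondeg}
The triple $(\Gamma,N,P_t)$ is a period datum.
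\end{proposition}
\begin{proof}
Both sides of \eqref{E:nondeg} have real dimension $2n$, so it suffices to prove surjectivity for $t=0$. Every real linear form on $V$ is $\Im a$ for some $a\in V^*$. Suppose that $\Im a$ vanishes on the image. This means that $aP_0$ is real on $M$ and zero on $\Lambda$. The real number $c(D)=aP_0(b(D))$ then depends only on the image of $D$ in $X_0$, so it takes finitely many values.

Let $D$ be a component for which $c(D)$ is maximal. Off the double locus, the function $z-\frac{\log t}{2\pi i}P_t(b(D))$ restricts to a holomorphic primitive $F$ of $\alpha|_D$, well defined modulo $P_0(M)$. So $u=\Im a(F)$ is single valued there. Near a point where $D=\{x_0=0\}$, formula \eqref{E:normal} gives
$$u=\frac1{2\pi}\sum_{j=1}^k\big(c(D)-aP_0(b_j)\big)\log|x_j|+\Im a(f).$$
The coefficients are nonnegative. So $u$ is plurisubharmonic on the compact connected manifold $D$, and is therefore constant. It follows that $a(\alpha)|_D=0$, and that $c$ is also maximal on every component meeting $D$. Since $X_0$ is connected, $a(\alpha)$ vanishes on all components. By \eqref{E:basis} we get $a=0$.
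\end{proof}

The notation of Sections \ref{S:comb} and \ref{S:construction} now applies to $A$. By Remark \ref{R:unique}, all models of $A$ give the same period datum up to a holomorphic change of frame on $\Delta$, and such a change does not affect the vectors $b(D)$. Near $x\in\wt X_0$, formula \eqref{E:normal} gives
\begin{equation}\label{E:ellx}
\ell=p_t\Big(\sum_{j=0}^k(-\log|x_j|)\,b_j\Big)+O(1).
\end{equation}

\begin{corollary}\label{C:onto}
The map $p:S(X)\to W$ is surjective.
\end{corollary}
\begin{proof}
Given $w\in W$, choose points $y_\nu\in\wt A$ with $t(y_\nu)\to0$ and $\ell(y_\nu)=\rho w$. Since $\pi$ is proper, after passing to a subsequence there are $\gamma_\nu\in\Gamma'$ such that $\gamma_\nu y_\nu$ converges in $\wt X$. By \eqref{E:ellx}, the sequence $\ell(\gamma_\nu y_\nu)/\rho$ is bounded. So $\gamma_\nu$ is bounded by \eqref{E:ell}, and a subsequence of $y_\nu$ converges to some $x\in\wt X_0$. Dividing \eqref{E:ellx} by $\rho$ and passing to the limit, we find $w\in p(\sigma_x)$.
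\end{proof}

\begin{proposition}\label{P:flat}
Suppose that no component $D$ of $X_0$ carries a nonzero effective divisor, supported on its double locus, whose class in $H^2(D,\R)$ is zero. Then $S(X)=W$. The hypothesis holds if all components are in Fujiki's class.
\end{proposition}
\begin{proof}
Let $\phi:M\to\Z$ vanish on $\Lambda$. Since $P_0$ is injective on $M_\R$, there is $a\in V^*$ with $\phi=\Im aP_0$ on $M$. The integer $\phi(b(D))$ depends only on the image of $D$ in $X_0$. Let $D$ be a component where it is maximal.

Let $E_1,\dots,E_l$ be the irreducible components of the double locus of $D$, and let $b_j$ be the vector of the other branch along $E_j$. By \eqref{E:normal}, the closed logarithmic form $2\pi i\,a(\alpha)|_D$ has residue $aP_0(b_j-b(D))$ along $E_j$. The residue divisor of a closed logarithmic form is an exact current. Taking imaginary parts of cohomology classes, we get
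$$\sum_j\phi\big(b(D)-b_j\big)[E_j]=0\quad\text{in }H^2(D,\R).$$
The coefficients are nonnegative, so they vanish. As $X_0$ is connected, $\phi\circ b$ is constant, and it is zero because $b$ takes the value $0$. This holds for all $\phi$, so $S(X)\subseteq W$. Corollary \ref{C:onto} gives equality.

If $D$ is in Fujiki's class, a nonzero effective divisor pulls back to a nonzero effective divisor on a K\"ahler modification of $D$. Its class is therefore nonzero.
\end{proof}

\section{Kulikov models}\label{S:Kulikov}

\subsection{The classification}\label{Sub:class}
In this subsection $X$ is a Kulikov model of $A$.

\begin{proposition}\label{P:parallel}
The forms $\alpha_1,\dots,\alpha_n$ are a basis of $\Omega$ at every point of $X$.
\end{proposition}
\begin{proof}
The line bundle $\det\Omega\cong K_X$ has a nowhere vanishing section $\omega$. Since the fibres are compact and connected, $\alpha_1\wedge\dots\wedge\alpha_n=\kappa(t)\,\omega$ for a holomorphic function $\kappa$ on $\Delta$. Up to a constant, the integral of $|\alpha_1\wedge\dots\wedge\alpha_n|^2$ over $X_t$ is the covolume of $\Pi_t(\Gamma)$. By Proposition \ref{P:nondeg}, it is comparable to $\rho^r$.

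On the other hand, cover $X_0$ by finitely many small coordinate polydiscs. In each of them, $\omega$ is a bounded multiple of $d\log x_1\wedge\dots\wedge d\log x_k\wedge dx_{k+1}\wedge\dots\wedge dx_n$, and $|t|\leq|x_j|\leq1$ on $X_t$ for $j\leq k$. So $\int_{X_t}|\omega|^2=O(\rho^n)$. It follows that $|\kappa(t)|^2\geq c\rho^{r-n}$ for some $c>0$, which forces $\kappa(0)\neq0$.
\end{proof}

The vector fields dual to the $\alpha_i$ commute and are tangent to the compact fibres of $\pi$. They integrate to an action of $V$ on $X$, and hence on $\wt X$, which extends the translations of $A$ and of $\wt A$. A \emph{stratum} of $\wt X_0$ is a connected component of the locus where $\wt X_0$ has a given number of branches. Since $V$ is connected, it preserves all strata and all components. It acts transitively on each stratum, by Proposition \ref{P:parallel}.

Let $x\in\wt X_0$, and let $U$ be a small polydisc around $x$ on which \eqref{E:normal} holds. Define
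\begin{equation}\label{E:Phi}
\Phi:U^*\times\C^{n-r}\to T\times\Delta^*,\qquad \Phi=\Big(x_0^{b_0}\cdots x_k^{b_k}\;\e\big(s_t(f)+h_t(w)\big),\ t\Big).
\end{equation}
By \eqref{E:normal}, this is a trivialization over $U^*$ of the principal bundle $T\times\Delta^*\to\wt A$. In particular, $\Phi$ is injective.

\begin{lemma}\label{L:unimodular}
The vectors $b_0,\dots,b_k$ are the vertices of a unimodular $k$-simplex. The map $\Phi$ extends holomorphically to a map from $U\times\C^{n-r}$ to the toric chart of this simplex, and the extension is a local isomorphism at $(x,0)$.
\end{lemma}
\begin{proof}
Along the fibres, the logarithmic differential of the first coordinate of $\Phi$ is the $M_\C$-valued form
$$\vartheta=\sum_jb_j\,d\log x_j+2\pi i\,\big(s_t(df)+h_t(dw)\big),$$
which is defined on all of $U\times\C^{n-r}$. It maps the $w$-directions isomorphically onto $\h_t$, and $P_t\vartheta=2\pi i\,\alpha$. By Proposition \ref{P:parallel}, it is everywhere an isomorphism from the relative logarithmic tangent space onto $M_\C$. At $(x,0)$ we have $\vartheta(\delta_j)=b_j-b_0$. So these $k$ vectors are linearly independent.

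Let $M_1$ be the lattice they span, let $M_1'$ be its saturation in $M$, and write $M=M_1'\oplus M_2$. Decompose
$$s_t(f)+h_t(w)=\sum_{j=1}^k\varphi_j\,(b_j-b_0)+\varphi',\qquad\varphi'\in M_2\otimes\C,$$
and put $\varphi_0=-\sum_{j\geq1}\varphi_j$. The formulas $y_j=x_j\exp(2\pi i\varphi_j)$ and $\lambda=\e(\varphi')$ define a holomorphic map
$$\Phi':U\times\C^{n-r}\to\C^{k+1}\times(M_2\otimes\C^*).$$
We have $\Phi=\mu\circ\Phi'$, where $\mu$ is the monomial map \eqref{E:chart}. The map $\Phi'$ commutes with $t$, pulls back $y_j$ to a unit times $x_j$, and is an isomorphism on relative logarithmic tangent spaces. So it pulls back $dy_0\wedge\dots\wedge dy_k$, wedged with an invariant volume form of $M_2\otimes\C^*$, to a nowhere vanishing form. Hence $\Phi'$ is a local isomorphism.

The map $\mu$ is an isogeny of algebraic tori. Its kernel is isomorphic to $M_1'/M_1$ and lies in $(\C^*)^{k+1}$, so it fixes the point $\Phi'(x,0)$, where all the $y_j$ vanish. If the kernel were nontrivial, every neighbourhood of this point would contain two points of the open torus with the same image under $\mu$. This contradicts the injectivity of $\Phi$. Therefore $M_1=M_1'$, and $\Phi'$ is the required extension.
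\end{proof}

In particular, the branches of $\wt X_0$ through a point belong to distinct components, and $\sigma_x$ depends only on the stratum $Z$ of $x$. We denote it by $\sigma_Z$. The faces of $\sigma_Z$ are the simplices of the strata whose closure contains $Z$.

\begin{lemma}\label{L:injective}
Let $c$ and $c'$ lie in the relative interiors of $\sigma_Z$ and $\sigma_{Z'}$, respectively. If $p(c)=p(c')$, then $Z=Z'$ and $c=c'$.
\end{lemma}
\begin{proof}
Write $c=\sum\xi_jb_j$ with $\xi_j>0$ and $\sum\xi_j=1$. Take coordinates centred at a point $x\in Z$. For small real $t>0$, let $y_t\in\wt A_t$ be the point with $x_j=t^{\xi_j}$ for $j\leq k$ and $x_j=0$ for $j>k$. Then $y_t\to x$ as $t\to0$. Define $\xi'_j$ and $y'_t\to x'\in Z'$ in the same way. By \eqref{E:ellx},
$$\ell(y'_t)-\ell(y_t)=\rho\,(p_t-p)(c'-c)+O(1)=O(1).$$
So $y'_t=y_t+v_t$, where
$$v_t=P_t(m_t)+\frac{i}{2\pi}P_t\big(\ell(y_t')-\ell(y_t)\big)$$
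and $m_t$ can be taken in a fixed bounded fundamental domain of $M$ in $M_\R$. Thus $v_t$ is bounded. Along a sequence $t\to0$ it converges to some $v\in V$. Since $\wt X$ is Hausdorff, $x'=v\cdot x$. Hence $Z=Z'$.

Number the branches at $x$ and at $x'$ in the same way. The pull-back of $x'_j$ under the action map $V\times\wt X\to\wt X$ is, near $(v,x)$, a unit times $x_j$. So $t^{\xi'_j-\xi_j}$ has a finite nonzero limit along our sequence. This gives $\xi'_j=\xi_j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $X$ be a Kulikov model. The simplices $\sigma_Z$ are unimodular by Lemma \ref{L:unimodular}, and their collection is closed under taking faces. By Lemma \ref{L:injective}, their relative interiors are disjoint and $p$ is injective on their union. Together with Corollary \ref{C:onto}, this shows that they form a Kulikov complex $\Sigma=\Sigma(X)$. It has $0$ as a vertex.

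By Lemma \ref{L:unimodular}, the identity of $A$ extends to a holomorphic map $X\to X_\Sigma$. It is a local isomorphism, because the maps $\Phi$ are $\C^{n-r}$-equivariant local isomorphisms. A local isomorphism of Hausdorff manifolds which is injective on a dense open set is injective. The map is also proper, hence surjective. So $X\cong X_\Sigma$.

Conversely, let $X=X_\Sigma$. Then $\wt X=Y_\Sigma/\C^{n-r}$, and \eqref{E:chart} shows that the component $Y_b/\C^{n-r}$ has vector $b$. So $\Sigma(X_\Sigma)=\Sigma$, and the two constructions are inverse to each other. The remaining assertions are Propositions \ref{P:parallel} and \ref{P:XSigma}.
\end{proof}

\subsection{Bimeromorphic Kulikov models}\label{Sub:exist}
Let $X$ be any model of $A$, and let $X^{(m)}$ be its pull-back under $t=\tau^m$.

\begin{proposition}\label{P:bimer}
Let $\Sigma$ be a Kulikov complex for $A^{(m)}$. The identity of $A^{(m)}$ extends to a bimeromorphic map $X^{(m)}\dashrightarrow X_\Sigma$ if and only if $mS(X)\subseteq|\Sigma|$.
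\end{proposition}
\begin{proof}
Let $x\in\wt X_0$, with a polydisc $U$ on which \eqref{E:normal} holds. Over $\tau\neq0$, the map $U^{(m)}\to A^{(m)}$ lifts to $T\times\Delta^*\subset Y_\Sigma$ as
\begin{equation}\label{E:lift}
\big(x_0^{b_0}\cdots x_k^{b_k}\;\e(s_t(f)),\ \tau\big).
\end{equation}

Suppose that $mS(X)\subseteq|\Sigma|$. The space $U^{(m)}$ is open in the product of $\C^{n-k}$ and the affine toric variety $\{\tau^m=x_0\cdots x_k\}$. The monomial part of \eqref{E:lift} maps the cone of this toric variety onto the cone over $m\sigma_x\times\{1\}$. The latter is covered by finitely many cones of the fan of $Y_\Sigma$. Their preimages form a finite subdivision, which defines a proper modification of $U^{(m)}$ on which the monomial map to $Y_\Sigma$ is holomorphic. The factor $\e(s_t(f))$ is a holomorphic map to $T$, and $T$ acts on $Y_\Sigma$. So \eqref{E:lift} is holomorphic on this modification as well. By the proper mapping theorem, the closure of the graph of the identity in $X^{(m)}\times_\Delta X_\Sigma$ is analytic. Both of its projections are proper modifications.

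Conversely, suppose that the identity extends to a bimeromorphic map. Let $d_0,\dots,d_k$ be positive integers with sum $d$, and put $c=\sum d_jb_j/d\in\sigma_x$. Consider the arc in $U^{(m)}$, with parameter $u$, given by
$$x_j=u^{md_j}\ \ (j\leq k),\qquad x_j=0\ \ (j>k),\qquad\tau=u^d.$$
By \eqref{E:lift}, the punctured arc has a lift to $T$ whose winding class in $\pi_1(T)=M$ is $dmc$.

The punctured arc avoids the indeterminacy locus, so its image extends to an arc in $X_\Sigma$. Lift this arc to $Y_\Sigma$. By \eqref{E:chart}, the winding class of the lift is $dc'$ for some $c'\in|\Sigma|$. The two lifts differ by a holomorphic map from the punctured disc to $G$. Its component in $\Gamma'$ is constant, and its component in $\C^{n-r}$ is null-homotopic. Hence $mc\in c'+m\Lambda\subseteq|\Sigma|$. The points $c$ are dense in $\sigma_x$ and $|\Sigma|$ is closed, so $m\sigma_x\subseteq|\Sigma|$.
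\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
(1) If $p$ is injective on $S(X)$, then $S(X)$ is a sheet by Corollary \ref{C:onto}. We conclude by Lemma \ref{L:exist}(2) and Proposition \ref{P:bimer}.

Conversely, let $X^{(m)}\dashrightarrow X'$ be a bimeromorphic map over $\Delta$ to a Kulikov degeneration. Over $\Delta^*$ it is holomorphic. Indeed, its indeterminacy locus has codimension at least two, so its complement in a small ball is simply connected. There the map lifts to the fibrewise universal cover of $X'$, and the lift extends by Hartogs' theorem. The same holds for the inverse map, so $X'$ is identified with $A^{(m)}$ over $\Delta^*$. The zero section extends to $X'$, being the image of an arc under a meromorphic map. Thus $X'$ is a Kulikov model of $A^{(m)}$, and $X'=X_\Sigma$ by Theorem \ref{ThmA}. Proposition \ref{P:bimer} gives $mS(X)\subseteq|\Sigma|$, so $p$ is injective on $S(X)$.

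(2) If the components are in Fujiki's class, then $S(X)=W$ by Proposition \ref{P:flat}. If $r=n$, then $M_\R=W$. In both cases Proposition \ref{P:bimer} applies with $m=1$ to any flat Kulikov complex. Such complexes exist by Lemma \ref{L:exist}(1).
\end{proof}

\subsection{Flat complexes}\label{Sub:flat}

\begin{proof}[Proof of Theorem \ref{ThmC}]
We have $S(X_\Sigma)=|\Sigma|$. So if all components are in Fujiki's class, then $\Sigma$ is flat by Proposition \ref{P:flat}.

Conversely, let $\Sigma$ be flat and let $b$ be a vertex. Put $L=W\cap M$ and $T_L=L\otimes\C^*$, and choose a complement $M'$ of $L$ in $M$. The fan of $Y_b$ is a complete fan in $W$. Hence $Y_b=Z\times^{T_L}T$ for a smooth compact toric variety $Z$ with torus $T_L$, and
$$Y_b/\C^{n-r}=Z\times^{T_L}\big(V/P_0(M)\big).$$
The space $V'=P_0(\ker p)=P_0(M_\R)\cap iP_0(M_\R)$ is a complex subspace of $V$. By \eqref{E:nondeg}, we have $V\cong W_\C\oplus V'$. Therefore
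$$Y_b/\C^{n-r}=(Z\times V')/M',$$
where $m\in M'$ acts on $Z$ by $\e(p(m))$, and on $V'$ by translation by $P_0(m-p(m))$. These translations form a lattice in $V'$, and $\e(p(m))$ lies in the compact subtorus of $T_L$. Let $Z'\to Z$ be a smooth projective toric modification. Take a K\"ahler form on $Z'$ invariant under the compact subtorus, and add a constant K\"ahler form on $V'$. The sum descends to $(Z'\times V')/M'$, which is a modification of our component. This proves (1).

By Proposition \ref{P:bimer}, the models $X_\Sigma$ and $X_{\Sigma'}$ are bimeromorphic if and only if $|\Sigma|\subseteq|\Sigma'|$. An inclusion of sheets is an equality, which proves (2).

If $r=0$, a sheet is a single point. If $r=n$, then $M_\R=W$. If $0<r<n$ and $m\geq2$, then $m\Lambda\neq L$, so Lemma \ref{L:exist}(3) applies to $A^{(m)}$. Together with (2), this proves (3).
\end{proof}

\section{Examples}\label{S:examples}

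\subsection{Trivial monodromy}
If $r=0$, the only Kulikov complex containing $0$ is the point $\{0\}$. So a Kulikov degeneration with trivial monodromy is a smooth family of tori. A semistable degeneration with irreducible central fibre is always Kulikov, because a generator of $\pi_*K_X$ has no zeros. We recover the theorem of Catanese \cite{Cat} that a smooth limit of tori is a torus.

\subsection{Two-dimensional tori}
Let $n=2$. If $r=2$, Kulikov models correspond to $\Lambda$-periodic unimodular triangulations of the plane, and the components are toric surfaces.

If $r=1$, then $M$ has rank $3$ and $W\cong\R$. A Kulikov complex is a periodic lattice path whose steps are primitive vectors $u$ with $p(u)>0$. The central fibre is a cycle of surfaces. Consider a vertex $b$ with incoming step $u$ and outgoing step $u'$. The fan of $Y_b$ consists of the two rays spanned by $-u$ and $u'$.
\begin{itemize}
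\item If $u=u'$, the component is a $\mathbb P^1$-bundle over an elliptic curve.
\item If $u\neq u'$, the universal cover of $Y_b$ is $(\C^2\setminus\{0\})\times\C$. By \eqref{E:Im}, the line $\h_0$ is not contained in the complex span of $u$ and $u'$, so it acts transitively on the factor $\C$. The component is therefore a Hopf surface, with fundamental group $M/\langle u,u'\rangle$.
\end{itemize}
Straight paths give the type II degenerations in the list of Kulikov and Persson. Each corner of the path contributes one Hopf surface.

\subsection{A Calabi--Eckmann component}
Let $E=\C/(\Z+\tau\Z)$, and let $u_1,u_2$ be the basis of $H_1(E,\Z)$ with periods $1,\tau$. Let $A$ be the family of abelian threefolds $(\C^*/t^{4\Z})^2\times E$. Then $M=\Z^2\oplus H_1(E,\Z)$, $\Lambda=4\Z^2$, and $p$ is the first projection.

Triangulate $\R^2$ by cutting each unit square along the diagonal that joins its two vertices with odd coordinate sum. The neighbours of $0$ are $\pm e_1$ and $\pm e_2$. Let $\varphi:\R^2\to H_1(E,\R)$ be affine on each triangle, with value $u_i$ on $e_i+\Lambda$ and value $0$ on all other vertices. The graph of $\varphi$ is a Kulikov complex.

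The rays of the fan at the vertex $0$ are spanned by $e_1+u_1$, $-e_1$, $e_2+u_2$ and $-e_2$, which form a basis of $M$. The corresponding toric variety is $(\C^2\setminus\{0\})^2$, and $\h_0=\C(u_2-\tau u_1)$ acts by
$$(y,y')\mapsto(e^{-2\pi i\tau w}y,\ e^{2\pi iw}y').$$
The quotient is a Calabi--Eckmann threefold, diffeomorphic to $S^3\times S^3$.

\subsection{Degenerations with no bimeromorphic Kulikov model}\label{Sub:nonexist}
Let $B$ be a torus of dimension $n-1\geq1$. Let $\mathcal B$ be the blow-up of $B\times\Delta$ at a point of the central fibre, with exceptional divisor $D$. Fix $q\in\C$ with $0<|q|<1$. Let $X$ be the quotient by $q^{\Z}$ of the complement of the zero section in the line bundle $\mathcal O_{\mathcal B}(D)$.

Then $X$ is a principal bundle over $\mathcal B$ under the elliptic curve $E=\C^*/q^\Z$, and the canonical section of $\mathcal O_{\mathcal B}(D)$ trivializes it away from $D$. So $X$ is a semistable model of the constant family with fibre $B\times E$, and $W=0$. Near a general point of the component lying over $D$, the coordinate of $\C^*$ is $t^{-1}$ times a unit. The vector of this component is therefore nonzero, and $S(X)$ is a segment. By Theorem \ref{ThmB}, no finite base change of $X$ is bimeromorphic to a Kulikov degeneration. In agreement with Theorem \ref{ThmB}(2), the component over $D$ is a Hopf manifold.

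\begin{thebibliography}{KKMS}

\bibitem[Bos]{Bos} F. Bosio, \emph{Vari\'et\'es complexes compactes: une g\'en\'eralisation de la construction de Meersseman et L\'opez de Medrano--Verjovsky}, Ann. Inst. Fourier 51 (2001).

\bibitem[Cat]{Cat} F. Catanese, \emph{Deformation in the large of some complex manifolds, I}, Ann. Mat. Pura Appl. 183 (2004), 261--289.

\bibitem[FPV]{FPV} M. Fava, N. Pagani, F. Viviani, \emph{A complete theory of smoothable compactified Jacobians of nodal curves}, arXiv preprint, December 2024.

\bibitem[HN]{HN} L. H. Halle, J. Nicaise, \emph{Motivic zeta functions of degenerating Calabi--Yau varieties}, Math. Ann. 370 (2018).

\bibitem[Ish]{Ish} H. Ishida, \emph{Complex manifolds with maximal torus actions}, J. Reine Angew. Math. 751 (2019).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

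\bibitem[Kul]{Kul} V. S. Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Math. USSR Izv. 11 (1977).

\bibitem[K\"un]{Kun} K. K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).

\bibitem[Mee]{Mee} L. Meersseman, \emph{A new geometric construction of compact complex manifolds in any dimension}, Math. Ann. 317 (2000).

\bibitem[Mum]{Mum} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972).

\bibitem[Nis]{Nis} K. Nishiguchi, \emph{Degeneration of K3 surfaces}, Japan. J. Math. 14 (1988).

\bibitem[PT]{PT} N. Pagani, O. Tommasi, \emph{Stability conditions for line bundles on nodal curves}, Forum Math. Sigma 12 (2024).

\bibitem[Per]{Per} U. Persson, \emph{On degenerations of algebraic surfaces}, Mem. Amer. Math. Soc. 189 (1977).

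\bibitem[PP]{PP} U. Persson, H. Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. 113 (1981).

\bibitem[SS]{SS} S. Schr\"oer, B. Siebert, \emph{Irreducible degenerations of primary Kodaira surfaces}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[Ste]{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[Yan]{Yan} X. Yang, \emph{Compact complex threefolds fibred by two-dimensional complex tori}, arXiv:2609.29666.

\end{thebibliography}

\end{document}
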